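\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Sharp Entropy Threshold for Euclidean Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete \(n\)-manifold of bounded curvature whose Perelman entropy is sufficiently close to zero is diffeomorphic to \(\R^n\). We show that the optimal threshold in this statement is \((1+o(1))/(6n)\). In particular, no threshold works in all dimensions. More generally, the least entropy deficit compatible with nonzero homology in a fixed degree \(k\) is \((1+o(1))k/(6n)\), and it has order \(k/n\) uniformly for \(k\le n/2\). The lower bounds come from an asymptotically sharp curvature estimate along the Ricci flow. The matching examples are warped products \(\R^{n-k}\times N\), where \(N\) is an arbitrary closed \(k\)-manifold.
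\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The logarithmic Sobolev inequality of Stam \cite{Stam} and Gross \cite{Gross} holds on Euclidean space at every scale, with Gaussians as extremals. Perelman's entropy \cite{Perelman} measures its failure on a Riemannian manifold \((M^n,g)\). For \(\tau>0\) and \(\int_MU^2\,dg=1\), put
\begin{align*}
\cW(g,U,\tau)=\int_M\Bigl(\tau\bigl(4|\nabla U|^2+RU^2\bigr)-U^2\log U^2\Bigr)dg-n-\frac n2\log(4\pi\tau),
\end{align*}
where \(R\) is the scalar curvature. Let \(\nu(M,g)\) be the infimum of \(\cW\) over all \(\tau\) and all compactly supported Lipschitz \(U\). Then \(\nu\) is scale invariant and nonpositive, and it vanishes on \(\R^n\).

Entropy close to zero forces regularity of the Ricci flow. This principle underlies Perelman's pseudolocality theorem \cite[\S10]{Perelman}, its entropy form due to Wang \cite{WangB}, and the \(\eps\)-regularity theorems of Hein--Naber \cite{HN} and Bamler \cite{Bamler}; see \cite{HP} for recent work on complete flows. It also restricts topology. If \(\nu\) is close enough to zero in terms of \(n\), then by \cite{WangB} the flow is immortal and \(t|\Rm|\) is small, and such a flow can only live on \(\R^n\); compare \cite{HL}. Thus
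\begin{align*}
\eta_n=\inf\bigl\{-\nu(M^n,g):\ M\text{ is not diffeomorphic to }\R^n\bigr\}
\end{align*}
is positive. Here and throughout, manifolds are connected and complete, with bounded curvature and dimension \(n\ge2\).

The arguments just mentioned proceed by contradiction and do not produce a value for \(\eta_n\). Their analytic inputs, such as the log-Sobolev inequality for conjugate heat-kernel measures \cite{HN}, have constants independent of \(n\). This raises the question of whether \(\eta_n\) stays bounded away from zero and, if not, how fast it decays. As far as we know, neither point has been settled. Our main theorem answers both.

\begin{theorem}\label{thm:main}
As \(n\to\infty\),
\begin{align*}
\eta_n=\frac{1+o(1)}{6n}.
\end{align*}
\end{theorem}

This is the case \(k=1\) of the next two results. The first says that homology in degree \(k\) requires an entropy deficit proportional to \(k/n\).

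\begin{theorem}[Entropy cost of topology]\label{thm:lower}
There are universal constants \(c,C>0\) with the following property. Let \(1\le k\le n\). Suppose that \(H_k(M^n;\Lambda)\ne0\) for some abelian group \(\Lambda\), or that \(k=1\) and \(M\) is not diffeomorphic to \(\R^n\). Then
\begin{align*}
-\nu(M,g)\ge\frac kn\,\max\left\{c,\ \frac16-C\Bigl(\frac kn\Bigr)^{1/6}\right\}.
\end{align*}
\end{theorem}

The second says that the homotopy type of any closed \(k\)-manifold is available at this cost.

\begin{theorem}[Examples]\label{thm:upper}
Let \((N^k,g_N)\) be closed, with \(1\le k\le n/2\) and \(n\ge12\). On \(M=\R^{n-k}\times N\) consider
\begin{align}
g=dx^2+\ell^2(1+|x|^2)\,g_N,
\label{eq:example}
\end{align}
where \(\ell\) is sufficiently large in terms of \(n\) and \((N,g_N)\). Then:
\begin{enumerate}
\item[(i)] \(-\nu(M,g)\le Ck/n\), with \(C\) universal;
\item[(ii)] \(-\nu(M,g)\le\bigl(\frac16+o(1)\bigr)k/n\) as \(n\to\infty\) with \(k\) fixed.
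\end{enumerate}
\end{theorem}

For instance, every finitely presented group is the fundamental group of manifolds with entropy arbitrarily close to zero.

The proof of Theorem~\ref{thm:lower} runs the Ricci flow and compares the curvature with the tensor \(E=\Ric+\nabla^2f-g/(2\tau)\) in Perelman's monotonicity formula. Tensors are always measured in the Hilbert--Schmidt norm. In this norm the passage from \(\Rm\) to \(\Ric\) loses a factor of order \(\sqrt n\), so the Ricci tensor must be kept out of the error terms. It cancels from the evolution of \(|\Rm|^2\), and in the weighted Bochner formula it appears only through \(E\). Writing \(\eta=-\nu\), we obtain
\begin{align}
t^2|\Rm|^2\le6\eta\,\bigl(1+C\eta^{1/6}\bigr)
\label{eq:intro-curvature}
\end{align}
for \(\eta\) below a universal constant. The factor \(\sqrt n\) is paid once, at the end. If \(\eta\) is somewhat smaller than \(k/(6n)\), then \(k\)-dimensional volumes grow more slowly than \(t^{k/2}\), while the injectivity radius is at least a multiple of \(\sqrt t\). Every \(k\)-cycle is therefore eventually too small to carry homology.

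The following computation explains the choice \eqref{eq:example}. Let \(k=1\) and let \(\tau\) be large. A centered Gaussian of scale \(\tau\) lives near \(|x|^2=2n\tau\). There, about \(n\) coordinate planes containing the circle direction have curvature close to \(-1/(2n\tau)\). Their sum is close to \(-1/(2\tau)\), which is the rate needed to expand the circle like \(\sqrt t\), whereas \(\tau^2|\Rm|^2\) is only about \(1/n\). To bound \(\nu\) we must control all test functions, and for the sharp constant we use the stability theorem of Dolbeault--Esteban--Figalli--Frank--Loss \cite{DEFFL}.

The coefficient \(1/6\) already occurs in small-scale expansions of the \(\cW\)-functional; see Cheng \cite{Cheng}. Estimate \eqref{eq:intro-curvature} extends its role to all scales, uniformly in the dimension. The link between a radial variable in high dimension and the time variable of a Ricci flow goes back to Perelman \cite[\S6]{Perelman}.

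Section~\ref{sec:defect} contains the weighted inequality between \(\Rm\) and \(E\), and Section~\ref{sec:flow} derives \eqref{eq:intro-curvature} from it. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:topology}. In Section~\ref{sec:warped} we reduce the entropy of \eqref{eq:example} to a Euclidean model and prove Theorem~\ref{thm:upper}(i). Section~\ref{sec:sharp} identifies the sharp constant and completes the proofs of Theorems~\ref{thm:upper} and~\ref{thm:main}.

\section{Curvature and the soliton defect}
\label{sec:defect}

In this section the metric is fixed. Let \(dm=e^{-f}dg\) be a smooth probability measure with \(\int|\nabla f|^2dm<\infty\), and put
\begin{align*}
E=\Ric+\nabla^2f-g.
\end{align*}
We write \(\|\cdot\|\) and \(\langle\cdot,\cdot\rangle\) for the norm and inner product of \(L^2(m)\). All constants, including those in \(O(\cdot)\), are universal.

Our convention is \(\nabla_i\nabla_jX_k-\nabla_j\nabla_iX_k=R_{ijkl}X_l\). Let \(\delta_l=-\nabla_l+\nabla_lf\) be the adjoint of \(\nabla_l\), and let \(L=\delta_l\nabla_l\) be the weighted rough Laplacian. For a tensor \(T\) with a distinguished index, we display only that index and write \(\delta T=\delta_lT_l\). Commuting derivatives gives
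\begin{align}
\nabla_j\delta T=\delta_l\nabla_jT_l+T_j+E_{jl}T_l+\Rm*T.
\label{eq:commute}
\end{align}
The only Ricci term has been absorbed into \(g+E\). The term \(\Rm*T\) has one summand for each of the other indices of \(T\), and every contraction in it pairs an index of \(\Rm\) with an index of \(T\). Hence \(|\Rm*T|\le C|\Rm||T|\) for tensors of rank at most five, which are all we need.

\begin{lemma}[Weighted Bochner formula]\label{lem:bochner}
If \(S,T\) are smooth and \(T\) has compact support, then
\begin{align}
\langle\delta S,\delta T\rangle=\int\nabla_lS_j\cdot\nabla_jT_l\,dm+\langle S,T\rangle+O\left(\int(|E|+|\Rm|)|S||T|\,dm\right).
\label{eq:bochner}
\end{align}
Suppose that \(S_{kl}\) and \(T_{kl}\) are antisymmetric in the distinguished index \(l\) and one other index \(k\). Then
\begin{align}
\nabla_lT_{kj}\cdot\nabla_jT_{kl}\le\tfrac12|\nabla T|^2.
\label{eq:algebra}
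\end{align}
If in addition \(\nabla_jS_{kl}+\nabla_kS_{lj}+\nabla_lS_{jk}=0\), then \(\nabla_lS_{kj}\cdot\nabla_jT_{kl}=\frac12\nabla S\cdot\nabla T\).
\end{lemma}

\begin{proof}
Pair \eqref{eq:commute} with \(S_j\) and integrate by parts to get \eqref{eq:bochner}. Let \(c(S)_{jkl}\) be the cyclic sum in the statement. Antisymmetry gives
\begin{align*}
c(S)_{jkl}\cdot\nabla_jT_{kl}=\nabla S\cdot\nabla T-2\nabla_lS_{kj}\cdot\nabla_jT_{kl}.
\end{align*}
The left side is zero if \(c(S)=0\), and equals \(\frac13|c(T)|^2\) if \(S=T\).
\end{proof}

On a gradient shrinking soliton the curvature tensor has zero weighted divergence; see, for example, \cite{MS}. We use the inhomogeneous form of this identity.

\begin{proposition}[Curvature from the defect]\label{prop:defect}
If \(|\Rm|\le A\le1\) on \(M\), then
\begin{align*}
\|\Rm\|^2\le6\|E\|^2+CA^3.
\end{align*}
\end{proposition}

\begin{proof}
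We may assume \(A>0\) and \(\|E\|\le A\). Then, for \(S=T\), the error in \eqref{eq:bochner} is \(O(A\|T\|_{L^4}^2)\).

Let \(P_{ijkl}\) be smooth, compactly supported, and antisymmetric in \((i,j)\) and in \((k,l)\). Assume that \(|P|\le A\) and \(\|(L+2)P\|\le2A\). Put
\begin{align*}
a_0=\|P\|^2,\qquad a_1=\|\nabla P\|^2,\qquad a_2=\|LP\|^2,
\end{align*}
so that \(\|(L+2)P\|^2=a_2+4a_1+4a_0\). Define
\begin{align*}
Q_{ijk}=\delta_lP_{ijkl},\qquad Z_{jk}=\delta_iQ_{ijk}.
\end{align*}

We first estimate \(Z\). Integration by parts gives
\begin{align*}
\int|\nabla P|^4dm\le A\int|\nabla P|^2\bigl(|LP|+2|\nabla^2P|\bigr)dm,
\qquad
\int|Q|^4dm\le3A\int|Q|^2|\nabla Q|\,dm.
\end{align*}
Therefore
\begin{align}
\|\nabla P\|_{L^4}^2\le2A\bigl(A+\|\nabla^2P\|\bigr),
\qquad
\|Q\|_{L^4}^2\le3A\|\nabla Q\|.
\label{eq:L4}
\end{align}
Apply \eqref{eq:bochner} to \(S=T=\nabla P\), with the derivative index distinguished. Since \(|[\nabla,\nabla]P|\le CA^2\),
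\begin{align*}
a_2=\|\nabla^2P\|^2+a_1+O\bigl(A^3+A^2\|\nabla^2P\|\bigr).
\end{align*}
It follows that \(\|\nabla^2P\|=O(A)\), that \(\|\nabla P\|_{L^4}=O(A)\), and that \(\|\nabla^2P\|^2=a_2-a_1+O(A^3)\).

Now apply Lemma~\ref{lem:bochner} to \(P\) and to \(\nabla P\), with the last index of \(P\) distinguished. This gives
\begin{align*}
\|Q\|^2&\le\tfrac12a_1+a_0+O(A^3),\\
\|\delta_l\nabla_jP_l\|^2&\le\tfrac12(a_2+a_1)+O(A^3).
\end{align*}
By \eqref{eq:algebra} we also have
\begin{align*}
2\langle\delta_l\nabla_jP_l,P_j\rangle=2\int\nabla_jP_l\cdot\nabla_lP_j\,dm\le a_1.
\end{align*}
By \eqref{eq:commute}, \(\nabla_jQ\) differs from \(\delta_l\nabla_jP_l+P_j\) by a tensor of \(L^2\)-norm \(O(A^2)\). Thus
\begin{align*}
\|\nabla Q\|^2\le\tfrac12a_2+\tfrac32a_1+a_0+O(A^3),
\end{align*}
and \(\|Q\|_{L^4}=O(A)\) by \eqref{eq:L4}. Since \(Q\) is antisymmetric in \((i,j)\), one more use of the lemma yields
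\begin{align}
\begin{aligned}
\|Z\|^2&\le\tfrac12\|\nabla Q\|^2+\|Q\|^2+O(A^3)\\
&\le\tfrac14(a_2+5a_1+6a_0)+O(A^3)
\le\tfrac38\|(L+2)P\|^2+O(A^3).
\end{aligned}
\label{eq:Z}
\end{align}

Next, the contracted Bianchi identity and the Ricci identity for \(\nabla f\) give
\begin{align*}
\nabla_iE_{jk}-\nabla_jE_{ik}=\delta_lR_{ijkl}.
\end{align*}
Hence \(\langle\delta\Rm,Q\rangle=2\langle E,Z\rangle\). By the second Bianchi identity, the last statement of Lemma~\ref{lem:bochner} applies with \(S=\Rm\) and \(T=P\). It gives
\begin{align*}
\langle\delta\Rm,Q\rangle=\tfrac12\langle\Rm,(L+2)P\rangle+O(A^3).
\end{align*}
Using \(4\|E\|\|Z\|\le3\|E\|^2+\frac43\|Z\|^2\) and \eqref{eq:Z}, we conclude that
\begin{align}
\langle\Rm,(L+2)P\rangle\le3\|E\|^2+\tfrac12\|(L+2)P\|^2+O(A^3).
\label{eq:dual}
\end{align}

It remains to choose \(P\). Let \(P_0=(L+2)^{-1}\Rm\), defined using the Friedrichs extension. This tensor is smooth, lies in \(W^{1,2}(m)\), and has the required antisymmetries. Kato's inequality gives \(|P_0|\le A/2\). Since the curvature is bounded, there are compactly supported cutoffs \(0\le\chi_j\le1\) with \(\chi_j\to1\) locally and \(|\nabla\chi_j|+|\Delta\chi_j|\to0\) uniformly. Because \(\nabla f\in L^2(m)\), we have \((L+2)(\chi_jP_0)\to\Rm\) in \(L^2(m)\). Inserting \(P=\chi_jP_0\) in \eqref{eq:dual} and letting \(j\to\infty\) proves the proposition.
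\end{proof}

\section{Curvature decay along the Ricci flow}
\label{sec:flow}

Let \((g_t)\) be Shi's solution of \(\partial_tg_t=-2\Ric\) with \(g_0=g\) \cite{Shi}. It has bounded curvature on compact time intervals and continues as long as the curvature stays bounded. For a point \((x,t)\) and \(0<s<t\), put \(\tau=t-s\), and write the conjugate heat-kernel measure based at \((x,t)\) as
\begin{align*}
dm_s=(4\pi\tau)^{-n/2}e^{-f_s}dg_s.
\end{align*}
Set \(E_s=\Ric+\nabla^2f_s-g_s/(2\tau)\).

We use Perelman's monotonicity \cite{Perelman} in the setting of complete flows of bounded curvature; see \cite{CTY,WangA}. It states that \(\nu(M,g_s)\ge\nu(M,g)\), that \(\int|\nabla f_s|^2dm_s<\infty\), and that the \(\cW\)-entropy of \(m_s\) at scale \(\tau\) equals \(-\int_s^t2(t-\sigma)\int|E_\sigma|^2dm_\sigma\,d\sigma\). In particular, with \(\eta=-\nu(M,g)\),
\begin{align}
\int_0^t2(t-s)\int_M|E_s|^2\,dm_s\,ds\le\eta.
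\label{eq:entropy-budget}
\end{align}

In an evolving orthonormal frame, the curvature satisfies \cite{Hamilton}
\begin{align*}
(\partial_t-\Delta)R_{ijkl}=2(B_{ijkl}-B_{ijlk}+B_{ikjl}-B_{iljk}),
\qquad B_{ijkl}=R_{iajb}R_{kalb}.
\end{align*}
No Ricci term is present, and \(|B|\le|\Rm|^2\). Hence, in every dimension,
\begin{align}
(\partial_t-\Delta)|\Rm|^2\le16|\Rm|^3.
\label{eq:Rm-evolution}
\end{align}

\begin{theorem}[Curvature decay]\label{thm:decay}
There are universal constants \(\eta_0,C>0\) such that, if \(\eta=-\nu(M,g)\le\eta_0\), then the flow exists for all \(t\ge0\) and
\begin{align*}
t^2|\Rm|^2\le6\eta\,\bigl(1+C\eta^{1/6}\bigr)\le1.
\end{align*}
\end{theorem}

\begin{proof}
For \(T\) in the interval of existence, put \(A(T)=\sup_{M\times[0,T]}t|\Rm|\). This is continuous in \(T\) by Shi's estimates, and \(A(0)=0\). Suppose that \(0<A=A(T)\le1/8\), and let \(\eps=A^{1/3}\).

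Fix \((x,t)\) with \(0<t\le T\), and rescale so that \(t=1\). For \(s\in[\eps,1)\), the metric \(g_s/(2\tau)\) has curvature at most \(2\tau A/s\le1\). Applying Proposition~\ref{prop:defect} to this metric and the measure \(m_s\), and scaling back, we get
\begin{align*}
\int|\Rm|^2dm_s\le6\int|E_s|^2dm_s+CA^3s^{-3}.
\end{align*}
By \eqref{eq:Rm-evolution} and the maximum principle,
\begin{align*}
|\Rm|^2(x,1)\le\int|\Rm|^2dm_s+8A^3s^{-2}.
\end{align*}
Combine these inequalities, multiply by \(2(1-s)\), and integrate over \([\eps,1)\). By \eqref{eq:entropy-budget},
\begin{align*}
(1-\eps)^2|\Rm|^2(x,1)\le6\eta+CA^3\eps^{-2}.
\end{align*}
Taking the supremum over \((x,t)\) gives
\begin{align}
A^2\le6\eta+C_1A^{7/3}
\label{eq:bootstrap}
\end{align}
with \(C_1\) universal.

Choose \(A_0\le1/8\) with \(C_1A_0^{1/3}\le1/2\), and then \(\eta_0\) with \(12\eta_0<A_0^2\). Whenever \(A(T)\le A_0\), inequality \eqref{eq:bootstrap} gives \(A(T)^2\le12\eta<A_0^2\). By continuity, \(A(T)^2\le12\eta\) throughout the interval of existence, so the flow is immortal. Substituting this bound into \eqref{eq:bootstrap}, and decreasing \(\eta_0\) if necessary, finishes the proof.
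\end{proof}

\section{Topological consequences}
\label{sec:topology}

We now compare the growth of \(k\)-dimensional volumes with the parabolic scale. Constants depending on \(n\) are harmless here, because only exponents of \(t\) are compared.

\begin{proposition}\label{prop:topology}
Let \(1\le k\le n\). Suppose that \(\nu(M,g)>-\infty\), that the flow is immortal, and that
\begin{align*}
t|\Rm|\le A,\qquad A^2<\frac{k}{n+k-2}.
\end{align*}
Then \(H_k(M;\Lambda)=0\) for every abelian group \(\Lambda\). If \(k=1\), then \(M\) is diffeomorphic to \(\R^n\).
\end{proposition}

\begin{proof}
Let \(e_1,\dots,e_n\) be orthonormal, with sectional curvatures \(K_{ij}\). Then
\begin{align*}
\sum_{i\le k}\Ric(e_i,e_i)=2\sum_{i<j\le k}K_{ij}+\sum_{i\le k<j}K_{ij},
\qquad
|\Rm|^2\ge4\sum_{i<j}K_{ij}^2.
\end{align*}
By the Cauchy--Schwarz inequality, the trace of \(\Ric\) on any \(k\)-plane has absolute value at most \(\alpha/t\), where
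\begin{align*}
\alpha=\frac A2\sqrt{k(n+k-2)}<\frac k2.
\end{align*}
Thus, for \(t\ge1\), the \(k\)-dimensional Jacobian of a fixed map into \(M\) grows by at most the factor \(t^\alpha\). With respect to \(\hat g_t=g_t/t\), it tends to zero like \(t^{\alpha-k/2}\).

The metrics \(\hat g_t\) satisfy \(|\Rm|\le1\) and have entropy at least \(\nu(M,g)\). Perelman's noncollapsing argument \cite[\S4]{Perelman} and \cite{CGT} give a lower bound \(i_0>0\) for their injectivity radii, independent of \(t\).

If \(k=1\), the \(\hat g_t\)-diameter of any compact set tends to zero. Every compact set therefore lies in a geodesic ball diffeomorphic to \(\R^n\). By the Brown--Stallings lemma \cite{Milnor}, \(M\) is diffeomorphic to \(\R^n\).

For general \(k\), fix \(\rho>0\), independent of \(t\), such that \(\hat g_t\)-balls of radius \(2\rho\) are strongly convex. Cover \(M\) by such balls, centered at a maximal \(\rho\)-separated set, and let \(\mathcal N_t\) be the nerve, realized with standard simplices. A partition of unity built from distance functions defines a homotopy equivalence \(\Phi_t:M\to\mathcal N_t\). By volume comparison, \(\dim\mathcal N_t\) and the Lipschitz constant of \(\Phi_t\) are bounded independently of \(t\).

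Represent a class in \(H_k(M;\Lambda)\) by finitely many smooth simplices, and let \(Y\) be the union of their images. Then \(\mathcal H^k(\Phi_t(Y))\to0\). The radial projections of Federer--Fleming \cite{FF} deform this compact set into the \(k\)-skeleton and multiply its measure by a bounded factor. For large \(t\), the resulting set misses an interior point of every \(k\)-simplex, so it deforms further into the \((k-1)\)-skeleton. Hence the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let \(\eta=-\nu(M,g)\). We may assume \(\eta<k/n\). If \(\eta>\eta_0\), then \(k/n>\eta_0\), and the claim holds once \(c\le\eta_0\) and \(C\ge\eta_0^{-1/6}\). If \(\eta\le\eta_0\), then Theorem~\ref{thm:decay} and Proposition~\ref{prop:topology} force
\begin{align*}
6\eta\bigl(1+C\eta^{1/6}\bigr)\ge\frac k{n+k-2}\ge\frac{k/n}{1+k/n}.
\end{align*}
Since \(\eta<k/n\le1\), both lower bounds follow.
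\end{proof}

\section{Warped products with small entropy}
\label{sec:warped}

We begin with notation for the Euclidean inequality. On \(\R^d\), let \(G(z)=(2\pi)^{-d/4}e^{-|z|^2/4}\) and \(c_d=d+\frac d2\log(2\pi)\). Put
\begin{align*}
J(v)=4\int|\nabla v|^2,\qquad h(v)=-\int v^2\log v^2.
\end{align*}
For \(v\ge0\) with \(\|v\|_2=1\), and for \(u\in\R\), define
\begin{align*}
\cD(v;u)=\tfrac12e^{-2u}J(v)+h(v)+d\,u-c_d,
\qquad
\cD(v)=\cD(v;0).
\end{align*}
A dilation of \(v\) has the same effect on \(\cD\) as a shift of \(u\).

Define \(b_1,b_2\) by \(J(v)=de^{-2b_1}\) and \(h(v)=h(G)+db_2\). The log-Sobolev inequality says that \(b_1\le b_2\). Since
\begin{align*}
\cD(v;u)=d\left(\tfrac12\bigl(e^{-2(u+b_1)}-1\bigr)+u+b_2\right),
\end{align*}
it follows that
\begin{align}
\cD(v;u)\ge d\,\Upsilon(u+\beta)\ge0
\quad\text{for all }\beta\in[b_1,b_2],
\qquad
\Upsilon(s)=\tfrac12(e^{-2s}-1)+s.
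\label{eq:scale-deficit}
\end{align}

From now on \(p=n-k\), and \((x,\theta)\) denotes a point of \(\R^p\times\R^k\). For \(a>0\), put
\begin{align}
u(x)=\tfrac12\log(a^2+|x|^2),
\qquad
V(x)=\frac k2|\nabla u|^2+\frac1{p|x|^2}.
\label{eq:uV}
\end{align}
Direct differentiation gives
\begin{align}
|\nabla u|\le\frac1{|x|},
\qquad
|\nabla^2u|^2\le\frac p{|x|^2}|\nabla u|^2,
\qquad
V\le\frac{k+1}{2|x|^2}.
\label{eq:u-bounds}
\end{align}
For compactly supported Lipschitz \(w\ge0\) with \(\|w\|_2=1\), define
\begin{align*}
\cF_a(w)=\iint\Bigl(2|\nabla_xw|^2+2e^{-2u}|\nabla_\theta w|^2+(ku-V)w^2-w^2\log w^2\Bigr)dx\,d\theta-c_n.
\end{align*}

\begin{lemma}[Reduction to a flat fiber]\label{lem:reduction}
The metric \eqref{eq:example} is complete and has bounded curvature. For sufficiently large \(\ell\),
\begin{align*}
\nu(M,g)\ge\inf_{a,w}\cF_a(w)-\frac k{p^2}.
\end{align*}
\end{lemma}

\begin{proof}
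The first statement follows from the warped product formulas, since \(\varphi=\sqrt{1+|x|^2}\) satisfies \(\varphi\ge1\) and has bounded first and second derivatives.

Fix \(\tau>0\). After dilating \(x\), the metric \(g/(2\tau)\) is \(dx^2+e^{2u}\ell^2g_N\), with \(a^2=1/(2\tau)\). We must bound its \(\cW\)-functional at scale \(1/2\). Its scalar curvature is
\begin{align*}
\ell^{-2}e^{-2u}R_N-2k\Delta u-k(k+1)|\nabla u|^2.
\end{align*}
For a test function \(U\), put \(w=e^{ku/2}|U|\). After an integration by parts the terms containing \(\Delta u\) cancel, and \(\cW+c_n\) equals
\begin{align}
\int\Bigl(2|\nabla_xw|^2+2e^{-2u}|\nabla_Nw|^2+\Bigl(ku-\frac k2|\nabla u|^2+\frac{e^{-2u}R_N}{2\ell^2}\Bigr)w^2-w^2\log w^2\Bigr).
\label{eq:W-warped}
\end{align}
Here the measure and gradients are those of \(\R^p\times(N,\ell^2g_N)\).

Put \(\kappa=p^{-2}\). Cover \((N,g_N)\) by finitely many volume-preserving charts that are \(e^\kappa\)-bi-Lipschitz, and choose subordinate smooth \(\chi_i\ge0\) with \(\sum\chi_i^2=1\). Write \(\chi_iw=\sqrt{\lambda_i}\,w_i\), with \(\|w_i\|_2=1\), discarding the pieces that vanish. Then \(w^2=\sum\lambda_iw_i^2\), so concavity gives \(h(w)\ge\sum\lambda_ih(w_i)\). Also
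\begin{align*}
|\nabla_Nw|^2=\sum_i\lambda_i|\nabla_Nw_i|^2-w^2\sum_i|\nabla_N\chi_i|^2.
\end{align*}
The last term and the term containing \(R_N\) contribute a potential bounded below by \(-C(N,p)\ell^{-2}e^{-2u}\). For large \(\ell\), this is at least \(-1/(p|x|^2)\), whatever the value of \(a\).

In each chart, dilated by \(\ell\), we have \(|\nabla_Nw_i|^2\ge e^{-2\kappa}|\nabla_\theta w_i|^2\). A further dilation of \(\theta\) by \(e^\kappa\) removes this factor and changes \(h(w_i)\) by \(k\kappa\). Thus \eqref{eq:W-warped} is at least \(\inf\cF_a+c_n-k\kappa\).
\end{proof}

We split a test function into its marginal and conditional parts. Put \(v(x)=\|w(x,\cdot)\|_{2}\), and let \(\omega_x=w(x,\cdot)/v(x)\) where \(v>0\) and \(\omega_x=0\) elsewhere. Then
\begin{align}
\cF_a(w)=\cD(v)+X_1+X_2-\int Vv^2\,dx,
\label{eq:split}
\end{align}
where
\begin{align*}
X_1=\int v^2\,\cD(\omega_x;u(x))\,dx\ge0,
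\qquad
X_2=2\int v^2\|\nabla_x\omega_x\|_2^2\,dx\ge0.
\end{align*}
Let \(j=J(v)/p\). By \eqref{eq:scale-deficit}, \eqref{eq:u-bounds} and Hardy's inequality \(\int v^2|x|^{-2}\le J(v)/(p-2)^2\),
\begin{align}
\cD(v)\ge\frac p2(j-1-\log j),
\qquad
\int Vv^2\le\frac p2\,\sigma j,
\qquad
\sigma=\frac{k+1}{(p-2)^2}.
\label{eq:hardy}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:upper}\textup{(i)}]
We have \(p\ge6\) and \(k\le p\), so \(\sigma\le1/2\). Dropping \(X_1\) and \(X_2\) from \eqref{eq:split} and minimizing in \(j\) gives
\begin{align*}
\cF_a(w)\ge\frac p2\log(1-\sigma)\ge-C\frac kp.
\end{align*}
Now apply Lemma~\ref{lem:reduction}.
\end{proof}

\section{The sharp constant}
\label{sec:sharp}

For fixed \(k\), the preceding proof gives the constant \(1/2\) in place of \(1/6\). The difference comes from \(X_1\) and \(X_2\), which cannot both be small. The first is small only if the width of \(\omega_x\) follows \(e^{-u(x)}\), and the second is small only if \(\omega_x\) barely depends on \(x\).

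We use the stability theorem of \cite{DEFFL} in the following form. There is a constant \(C\), independent of \(d\), such that every \(v\ge0\) on \(\R^d\) with \(\|v\|_2=1\) satisfies
\begin{align}
\min_{z\in\R^d}\|v-G(\cdot-z)\|_2^2\le C\,\cD(v).
\label{eq:stability}
\end{align}
Our other ingredient measures the width of a nearly Gaussian function by a linear functional. On \(\R^k\), put \(\psi=(|\theta|^2-k)G/k\), so that \(\langle\psi,G\rangle=0\) and \(\|\psi\|_2^2=2/k\). In this section constants may depend on \(k\).

\begin{lemma}[Width of a fiber]\label{lem:width}
Let \(\omega\ge0\) on \(\R^k\) satisfy \(\|\omega\|_2=1\) and \(\cD(\omega;u)\le1\), where \(|u|\le1\). If \(\rho=\|\omega-G\|_2\) is sufficiently small, then there is a number \(\beta\) with
\begin{align*}
|\beta-\langle\omega,\psi\rangle|\le C\rho^{3/2},
\qquad
\cD(\omega;u)\ge k\Upsilon(u+\beta).
\end{align*}
\end{lemma}

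\begin{proof}
Put \(b=\langle\omega,\psi\rangle=O(\rho)\), and note that \(\langle\omega-G,G\rangle=-\rho^2/2\). By \eqref{eq:scale-deficit}, it is enough to prove \(b_1\le b+C\rho^{3/2}\) and \(b_2\ge b-C\rho^{3/2}\).

Since \(-\Delta G=\frac k4(G-\psi)\), convexity gives
\begin{align*}
ke^{-2b_1}=J(\omega)\ge k+8\langle\omega-G,-\Delta G\rangle=k(1-\rho^2-2b).
\end{align*}
This proves the bound on \(b_1\).

For \(\phi(s)=-s^2\log s^2\), we have \(\phi''(s)\ge-6-4\log_+s\), and \(\phi'(G)\) is the sum of \(k\psi\) and a multiple of \(G\). Since \(G\le1\), Taylor's formula gives
\begin{align*}
kb_2=h(\omega)-h(G)\ge kb-C\rho^2-2\int(\omega-G)^2\log_+\omega.
\end{align*}
By H\"older's inequality, the last integral is at most \(\rho^{3/2}\bigl(\int\omega^2\log_+^4\omega\bigr)^{1/4}\). The hypotheses and \eqref{eq:scale-deficit} bound \(J(\omega)\), so the Sobolev inequality bounds \(\int\omega^2\log_+^4\omega\).
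\end{proof}

\begin{proposition}\label{prop:model}
For fixed \(k\), as \(p\to\infty\),
\begin{align*}
\inf_{a,w}\cF_a(w)\ge-\frac{(1+o(1))k}{6p}.
\end{align*}
\end{proposition}

\begin{proof}
Put \(\eps=p^{-1/2}\). It suffices to consider \(w\) with \(\cF_a(w)\le0\). All estimates below are uniform in such \(w\) and in \(a\).

\emph{Step 1: the marginal is nearly Gaussian.}
Since \(j\le2(j-1-\log j)+2\), formulas \eqref{eq:split} and \eqref{eq:hardy} give
\begin{align}
\cD(v)+X_1+X_2=O(\eps^2),
\qquad
J(v)=(1+o(1))p.
\label{eq:apriori}
\end{align}
By \eqref{eq:stability}, there is a translate \(G_0\) of \(G\) on \(\R^p\) with \(\|v-G_0\|_2=O(\eps)\). Let \(d\gamma=G_0^2\,dx\) and \(F=v/G_0\), so that \(\|F-1\|_{L^2(\gamma)}=O(\eps)\). Put
\begin{align*}
q=\int|\nabla u|^2d\gamma.
\end{align*}
The \(\gamma\)-average of a decreasing function of \(|x|\) is largest when \(\gamma\) is centered. In that case \(|x|^2/p\to1\) in probability, and its negative moments of each fixed order stay bounded. Hence \eqref{eq:u-bounds} gives
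\begin{align}
q\le\frac1{p-2},
\qquad
\|\nabla u\|_{L^4(\gamma)}=O(\eps),
\qquad
\int|\nabla^2u|^2d\gamma\le q+o(\eps^2).
\label{eq:q}
\end{align}

\emph{Step 2: the potential.}
We claim that
\begin{align}
\int Vv^2\le\frac k2q+o(\eps^2).
\label{eq:potential}
\end{align}
On \(\{|x|\ge\sqrt p/2\}\) we have \(V=O(\eps^2)\). There we may replace \(v^2dx\) by \(\gamma\), with error \(o(\eps^2)\), and \(\int V\,d\gamma=\frac k2q+O(\eps^4)\).

For the remaining ball, take cutoffs with \(\chi_1^2+\chi_2^2=1\) and gradients \(O(\eps)\), where \(\chi_1=1\) for \(|x|\le\sqrt p/2\) and \(\chi_1=0\) for \(|x|\ge3\sqrt p/4\). Then \(\|\chi_2v-G_0\|_2=o(1)\). The measure \(|\widehat G_0(\xi)|^2d\xi\) concentrates where \(4|\xi|^2=(1+o(1))p\), so Plancherel's theorem gives \(J(\chi_2v)\ge(1-o(1))p\). Since
\begin{align*}
J(\chi_1v)+J(\chi_2v)=J(v)+O(\eps^2),
\end{align*}
we get \(J(\chi_1v)=o(p)\). Hardy's inequality now gives \(\int V\chi_1^2v^2=o(\eps^2)\), which proves \eqref{eq:potential}.

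\emph{Step 3: the fibers are close to a single Gaussian.}
Let \(F_-=\min\{F,1\}\), \(F_+=\max\{F,1\}\), and \(\Psi(s)=s^2\log s^2-s^2+1\). Then \(\Psi(F)=\Psi(F_-)+\Psi(F_+)\), and
\begin{align*}
\cD(v)=2\int|\nabla F|^2d\gamma-\int\Psi(F)\,d\gamma.
\end{align*}
The Gaussian log-Sobolev inequality for \(F_+\) reads
\begin{align*}
2\int|\nabla F_+|^2d\gamma\ge\int\Psi(F_+)\,d\gamma-\Psi\bigl(\|F_+\|_{L^2(\gamma)}\bigr).
\end{align*}
Subtracting, and using \(\Psi(s)\le C(s-1)^2\) on \([0,2]\), we obtain
\begin{align}
\int|\nabla F_-|^2d\gamma=O(\eps^2).
\label{eq:Fminus}
\end{align}

Consider the \(L^2(\R^k)\)-valued Lipschitz function
\begin{align*}
\Gamma_x=F_-(x)\,\omega_x=\frac{w(x,\cdot)}{\max\{v(x),G_0(x)\}}.
\end{align*}
By \eqref{eq:apriori} and \eqref{eq:Fminus}, \(\int\|\nabla\Gamma\|_2^2\,d\gamma=O(\eps^2)\). The Gaussian Poincar\'e inequality shows that both \(\Gamma\) and \(u\) are within \(O(\eps)\) of their means in \(L^2(\gamma)\). By Chebyshev's inequality, there is a point \(x_*\) at which \(\Gamma\) and \(u\) are within \(O(\eps)\) of their means, \(|F-1|=O(\eps)\), and \(\cD(\omega_{x_*};u(x_*))=O(\eps^2)\).

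Dilating \(\theta\) and adding the corresponding constant to \(u\) changes none of \(X_1,X_2,q\). We may thus assume \(u(x_*)=0\). By \eqref{eq:stability}, after translating \(\theta\), we have \(\|\omega_{x_*}-G\|_2=O(\eps)\). Therefore
\begin{align*}
\int\bigl(\|\Gamma_x-G\|_2^2+u^2\bigr)d\gamma=O(\eps^2).
\end{align*}
Put \(b(x)=\langle\Gamma_x,\psi\rangle\). Both \(b\) and \(u\) have norm \(O(\eps)\) in \(W^{1,2}(\gamma)\).

\emph{Step 4: estimates for the width.}
Let \(\Omega\) be the set where \(|F-1|\), \(\|\Gamma_x-G\|_2\) and \(|u|\) are at most \(\eps^{3/4}\), and where \(\cD(\omega_x;u)\le1\). Then \(\gamma(\Omega^c)=o(1)\). On \(\Omega\),
\begin{align*}
\|\omega_x-G\|_2\le2\eps^{3/4},
\qquad
b=\langle\omega_x,\psi\rangle+O(\eps^{3/2}).
\end{align*}
Since \(\Upsilon(s)=s^2+O(s^3)\), Lemma~\ref{lem:width} gives
\begin{align*}
|u+b|\le(1+o(1))\,F\sqrt{\cD(\omega_x;u)/k}+O(\eps^{9/8})
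\qquad\text{on }\Omega.
\end{align*}
The log-Sobolev inequality and the variational formula for entropy imply that, for every \(\zeta\in W^{1,2}(\gamma)\),
\begin{align*}
\int_{\Omega^c}\zeta^2d\gamma\le\frac{1}{\log(1/\gamma(\Omega^c))}\int\bigl(2|\nabla\zeta|^2+\zeta^2\bigr)d\gamma.
\end{align*}
Applying this to \(\zeta=u+b\), we conclude that
\begin{align}
\|u+b\|_{L^2(\gamma)}\le\sqrt{X_1/k}+o(\eps).
\label{eq:X1}
\end{align}

For the gradient, we have
\begin{align*}
|\nabla b|\le\sqrt{2/k}\,F\,\|\nabla_x\omega_x\|_2+|\nabla F_-|\,|\langle\omega_x,\psi\rangle|.
\end{align*}
The first term has \(L^2(\gamma)\)-norm \(\sqrt{X_2/k}\). The function \(\langle\omega_x,\psi\rangle\) is bounded, and it is \(o(1)\) on \(\Omega\), so its \(L^4(\gamma)\)-norm is \(o(1)\). H\"older's inequality, \eqref{eq:q} and \eqref{eq:Fminus} give
\begin{align}
\int|\nabla u||\nabla b|\,d\gamma\le\sqrt{qX_2/k}+o(\eps^2).
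\label{eq:X2}
\end{align}

\emph{Step 5: conclusion.}
Let \(L_\gamma\) be the nonnegative Ornstein--Uhlenbeck operator of \(\gamma\). By the Bochner formula and \eqref{eq:q},
\begin{align*}
\|L_\gamma u\|_{L^2(\gamma)}^2=\int\bigl(|\nabla^2u|^2+|\nabla u|^2\bigr)d\gamma\le2q+o(\eps^2).
\end{align*}
Integrating by parts and using \eqref{eq:X1} and \eqref{eq:X2}, we find
\begin{align*}
q&=\int(u+b)\,L_\gamma u\,d\gamma-\int\nabla u\cdot\nabla b\,d\gamma\\
&\le\sqrt{2qX_1/k}+\sqrt{qX_2/k}+o(\eps^2)\\
&\le\sqrt{3q(X_1+X_2)/k}+o(\eps^2)
\le\frac q2+\frac{3(X_1+X_2)}{2k}+o(\eps^2).
\end{align*}
Thus \(X_1+X_2\ge kq/3-o(\eps^2)\). By \eqref{eq:split}, \eqref{eq:potential} and \eqref{eq:q},
\begin{align*}
\cF_a(w)\ge\frac{kq}3-\frac{kq}2-o(\eps^2)\ge-\frac k{6p}-o\Bigl(\frac1p\Bigr),
\end{align*}
as required.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:upper}\textup{(ii)} and~\ref{thm:main}]
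Theorem~\ref{thm:upper}(ii) follows from Lemma~\ref{lem:reduction} and Proposition~\ref{prop:model}, since \(p/n\to1\). Taking \(N=S^1\) gives \(\eta_n\le(1+o(1))/(6n)\). The reverse inequality is Theorem~\ref{thm:lower} with \(k=1\).
\end{proof}

\begin{remark}
The factor \(6\) in Theorem~\ref{thm:decay} cannot be replaced by a smaller universal constant. Otherwise, for large \(n\), Proposition~\ref{prop:topology} would apply to the metrics \eqref{eq:example} on \(\R^{n-1}\times S^1\) and would show that this manifold is diffeomorphic to \(\R^n\).
\end{remark}

\end{document}
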